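\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{The Singularities of a Generic Hele-Shaw Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension and for almost every smooth initial domain, the Hele-Shaw flow has only finitely many singular points in space-time, and that each of them is nondegenerate. The same holds for the family of obstacle problems obtained by raising generic boundary data. The proof is a transversality argument on the moduli space of singular solutions. Its main ingredient is a lower bound for harmonic functions that vanish on an arbitrary thin set.
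\end{abstract}

\section{Introduction}

When a viscous fluid is injected at a point of a porous medium, or between two nearby plates, the region $\Omega_t$ that it occupies grows by the Hele-Shaw flow. In suitable units the pressure is the Green function $g_t$ of $\Omega_t$ with pole at the origin, and the boundary moves with velocity $-\nabla g_t$. We consider this flow in $\R^n$, $n\ge2$, with constant permeability, starting from a bounded smooth domain $D$ that contains the origin.

In the plane, Ross and Witt Nystr\"om \cite{RW} lifted the domains $\Omega_t$ to holomorphic discs, and deduced short time existence from the smoothness of a moduli space. They also observed that their family of discs continues for all time, at the price of singularities and changes of topology. Those singularities are the subject of this paper.

The continuation comes from the weak formulation \cite{EJ,G,Sa1}, in which $u_t=\int_0^tg_s\,ds$ is replaced by the compactly supported solution of the obstacle problem
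\begin{equation}\label{eq:HS}
\Delta u_t=\chi_{\{u_t>0\}}-\chi_D-t\delta_0,\qquad u_t\ge0,\qquad \Omega_t=\{u_t>0\}.
\end{equation}
By work of Caffarelli \cite{C1,C2} and Kinderlehrer--Nirenberg \cite{KN}, $\partial\Omega_t$ is a real analytic hypersurface away from its \emph{singular points}. These are the points $x$ at which
\begin{equation}\label{eq:sing}
u_t(x+y)=p(y)+o(|y|^2)
\end{equation}
for a quadratic form $p\ge0$ with $\Delta p=1$. We call the rank of $p$ the \emph{rank} of $x$.

Singular points cannot be perturbed away. If $D$ encloses a bubble of air then the points at which the bubble is last seen are singular, and every nearby initial domain also has a bubble. Nor need they be isolated, as one sees from a toroidal bubble in a rotationally symmetric flow in $\R^3$. The most one can hope for is the behaviour of the level sets of a Morse function: a generic flow should have finitely many singular points, all nondegenerate.

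Previous work has mostly concerned the size of the set of singular times. This is tied to Schaeffer's conjecture \cite{Sch} that a single generic obstacle problem has no singular points. For strictly increasing families of solutions, the singular times have measure zero when $n=2$ by Monneau \cite{M}, when $n\le4$ by Figalli, Ros-Oton and Serra \cite{FRS}, and when $n=5$ by Kim \cite{Kim}. In the plane, where Sakai \cite{Sa2} classified the singularities, Franceschini and Zato\'n \cite{FZ} showed that the singular times of the Hele-Shaw flow are countable. Collins, Kim and Munoz \cite{CKM} study the rate at which the fluid closes in on a singular point. For mean curvature flow, generic finiteness of singularities is the subject of recent work of Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}.

\section{Summary of Results}

Write $\|w\|_{x,r}$ for the root mean square of $w$ over $B_r(x)$. At a singular point of rank one, choose coordinates $y=(y',y_n)$ with $p=\frac12y_n^2$. As we recall in Lemma \ref{lem:cubic}, there is then an expansion $u_t(x+y)=\frac12y_n^2+q(y)+o(|y|^3)$ in mean square, where
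\begin{equation}\label{eq:q}
q(y)=-|y_n|\,Q(y')+y_nP(y')+\tfrac16\big(|y_n|^3\Delta Q-y_n^3\Delta P\big)
\end{equation}
for quadratic forms $P$ and $Q$ with $Q\ge0$.

\begin{definition}\label{def:nd}
A singular point $x$ of rank one is \emph{nondegenerate} if $Q$ is positive definite. A singular point of rank at least two is \emph{nondegenerate} if there is no unit vector $\xi$ with $\|\xi\cdot\nabla u_t\|_{x,r}=O(r^{3/2})$ as $r\to0$.
\end{definition}

The model for rank one is a collision of two fronts separated by a gap of width $2Q(y')$. The model for higher rank is the pinching of a neck of air, or the disappearance of a bubble. There the condition replaces invertibility of the Hessian: no first derivative may vanish to high order.

To say what generic means, fix functions $\psi_1,\psi_2,\ldots\in C^\infty(\partial D)$ whose span is dense in $C(\partial D)$, with $\sum_i\|\psi_i\|_{C^k}<\infty$ for all $k$ and $\sum_i\|\psi_i\|_{C^0}$ small. For $a\in[-1,1]^{\mathbb N}$ put $\psi_a=\sum a_i\psi_i$, and let $D_a$ be the smooth domain bounded by the normal graph of $\psi_a$ over $\partial D$. We give $[-1,1]^{\mathbb N}$ the product of the uniform probability measures. Our main result is the following.

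\begin{theorem}\label{thm:main}
Let $n\ge2$. For almost every $a$, the Hele-Shaw flow starting from $D_a$ has only finitely many singular points $(x,t)$ in $\R^n\times(0,\infty)$, and all of them are nondegenerate. In particular, the initial domains with this property are dense in the $C^\infty$ topology.
\end{theorem}

Thus $\partial\Omega_t$ is a real analytic hypersurface at all but finitely many times, and at each of those times it is so away from finitely many points. The results quoted above hold for every flow, in low dimensions. Ours concerns almost every flow, a restriction that the toroidal bubble shows to be necessary. One half of the proof needs no genericity:

\begin{theorem}\label{thm:isolated}
In any Hele-Shaw flow, a nondegenerate singular point is isolated among the singular points in space-time.
\end{theorem}

The same arguments apply to the standard family of obstacle problems considered in \cite{M,FRS,Kim}.

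\begin{theorem}\label{thm:dirichlet}
Let $f\in C^\infty(\partial D)$ with $\min f>\sum_i\|\psi_i\|_{C^0}$, and let $u_{t,a}\ge0$ solve
\[\Delta u_{t,a}=\chi_{\{u_{t,a}>0\}}\ \text{ in }D,\qquad u_{t,a}=f+\psi_a+t\ \text{ on }\partial D.\]
For almost every $a$ there are only finitely many pairs $(x,t)$ with $t\ge0$ and $x$ a singular point of $u_{t,a}$, and all of them are nondegenerate.
\end{theorem}

This implies Schaeffer's conjecture for this equation. The main content, however, is the description of the singularities that survive in generic one-parameter families.

\begin{center}*\end{center}

As in \cite{RW}, we study a moduli space through a linearised operator. Here the moduli space consists of solutions with a marked singular point. We show that being singular imposes one more condition than there are parameters for the marked point. A degenerate point can moreover be moved, to first order, without changing the solution. A Sard type argument then shows that almost every flow misses the degenerate points.

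The linearised solutions are harmonic functions that vanish on the air region $K$, and counting conditions means producing enough of them that decay slowly at the singular point. For rank at least two, $K$ has negligible capacity on small scales and a three ball argument suffices. For rank one, $K$ is close to a hyperplane, but it may fill the hyperplane at some scales and be absent at others. The main new step, Proposition \ref{prop:lower}, is a lower bound that uses no information about $K$ beyond its thinness. It rests on a weighted positivity property of the half-space Dirichlet-to-Neumann operator. Proving such properties by the Mellin transform is a method of Maz'ya and Eilertsen, see \cite{Ei}. We also rely on the frequency formula of Figalli and Serra \cite{FS} and on the frequency gap of Franceschini and Savin \cite{FrS}.

\medskip
\noindent{\bf Terminology:} Domains are connected. We put $H=\{y_n=0\}$ and $\|w\|_r=\|w\|_{0,r}$. Even and odd refer to reflection in $H$. A \emph{local solution} is a function $u\ge0$ on an open set with $\Delta u=\chi_{\{u>0\}}$. Functions in $H^1$ are taken quasi-continuous, and they \emph{vanish} on a set if they do so outside a set of zero capacity.

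\section{Linearising the Hele-Shaw flow}

\subsection{Local solutions}

We use the following standard facts \cite{C2}. Local solutions satisfy interior $C^{1,1}$ estimates. Under locally uniform convergence of local solutions, limits of singular points are singular. If $u(y)>0$, then the supremum of $u$ over the component of $\{u>0\}\cap B_\rho(y)$ containing $y$ is at least $\rho^2/2n$. We also use Monneau's formula \cite{M}: if $x$ is singular and $p\ge0$ is \emph{any} quadratic form with $\Delta p=1$, then
\begin{equation}\label{eq:monneau}
r\mapsto r^{-2}\|u-p(\cdot-x)\|_{x,r}\quad\text{is nondecreasing.}
\end{equation}

Call $w\in H^1_{loc}$ \emph{admissible} if its positive and negative parts are both subharmonic. The difference of two local solutions is admissible. So is a function in $H^1_{loc}$ that vanishes on a closed set and is harmonic elsewhere. An admissible function satisfies
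\begin{equation}\label{eq:adm}
\Delta(w^2)\ge2|\nabla w|^2,
\end{equation}
so its $L^2$ norm controls its $L^\infty$ and $H^1$ norms on compact subsets. In particular a sequence of admissible functions that is bounded in $L^2_{loc}$ has a subsequence converging, in $L^2_{loc}$ and weakly in $H^1_{loc}$, to an admissible function.

\subsection{Weak solutions}

For $b=(t,a)$ with $t>0$, let $u_b$ solve \eqref{eq:HS} with initial domain $D_a$, and put $\Omega_b=\{u_b>0\}$ and $K_b=\{u_b=0\}$. We omit $a$ when it is fixed. The solution obeys the comparison principle, increases with $t$, and depends continuously on $b$, locally uniformly away from the origin \cite{G,Sa1}. The set $\Omega_b$ is bounded and connected. It contains $\overline{D_a}$ by the Hopf lemma, so $u_b$ is a local solution near $K_b$.

\begin{lemma}\label{lem:compact}
The singular points of a Hele-Shaw flow form a compact subset of $\R^n\times(0,\infty)$.
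\end{lemma}

\begin{proof}
The set is closed, so we need only exclude large and small times. Comparison with the flows starting from two balls $B_\rho\subset D\subset B_{\rho'}$ shows that, after rescaling lengths by $t^{1/n}$, $u_t$ converges as $t\to\infty$ to a radial solution with no singular points.

For small $t$, let $g$ be the Green function of $D$ with pole at $0$, let $d=\dist(\cdot,D)$, and extend $h=|\nabla g|$ from $\partial D$ to be constant along normals. Put $v=\frac12c_1(c_2th-d)_+^2$ outside $D$, and extend $v$ continuously so that $v-tg$ is harmonic in $D$. Outside $\overline D$ we have $\Delta v=(c_1+O(t))\chi_{\{v>0\}}$, and the outward normal derivative jumps across $\partial D$ by $(1-c_1c_2)th+O(t^2)$. So for small $t$ the function $v$ is a supersolution if $c_1<1<c_1c_2$ and a subsolution if $c_1>1>c_1c_2$. Letting $c_1,c_2\to1$, we see that $\partial\Omega_t$ lies at distance $(h+o(1))t$ from $D$. We also see that, for $x\in\partial\Omega_t$, every limit of $t^{-2}u_t(x+ty)$ as $t\to0$ has the form $\frac12(e\cdot y)_+^2$ near $y=0$. The origin is not singular for this solution.
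\end{proof}

\begin{lemma}\label{lem:green}
Let $x$ be a singular point of $u_t$, and extend $g_t$ by zero. Then $\|g_t\|_{x,r}\ge cr^{3/2}$ for small $r$. If the rank is at least two then $\|g_t\|_{x,r}\ge cr^{1/2}$.
\end{lemma}

\begin{proof}
For every $\epsilon>0$, the cone $\{x+y:\dist(y,\ker p)\ge\epsilon|y|>0\}$ lies in $\Omega_t$ near $x$. Compare $g_t$ with the positive homogeneous harmonic function on a component of this cone that vanishes on its lateral boundary. As $\epsilon\to0$ the degree of this function tends to $1$ if $\ker p$ is a hyperplane. Otherwise $\ker p$ has zero capacity and the degree tends to $0$.
\end{proof}

\subsection{Jacobi fields}

Let $\mu_b=t\delta_0+\chi_{D_a}$, and let $G_b$ be the Green operator of $\Omega_b$, with values extended by zero. The function $u_{b'}-u_b$ is nonnegative on $K_b$, and its Laplacian in $\Omega_b$ is at most $\mu_b-\mu_{b'}$. The maximum principle, and the same argument with $b$ and $b'$ exchanged, give for nearby $b,b'$
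\begin{equation}\label{eq:sandwich}
G_b(\mu_{b'}-\mu_b)\le u_{b'}-u_b\le G_{b'}(\mu_{b'}-\mu_b).
\end{equation}
In particular $(u_{t'}-u_t)/(t'-t)$ lies between $g_t$ and $g_{t'}$.

Let $\R^{1+N}$ be the space of variations of $(t,a_1,\ldots,a_N)$. For $\beta\in\R^{1+N}$ define the \emph{Jacobi field}
\[J_b\beta=G_b(\partial_\beta\mu_b)\in L^1(\R^n).\]
Here $\partial_t\mu_b=\delta_0$, while $\partial_{a_i}\mu_b$ is the measure on $\partial D_a\cong\partial D$ whose density is $\psi_i$ times a positive function independent of $i$. Outside $\overline{D_a}$, a Jacobi field is admissible and is harmonic off $K_b$. It is locally bounded there, locally uniformly in $b$. The Green function is lower semicontinuous in $b$, so $b\mapsto J_b\beta$ is Borel. It need not be continuous, which explains the hypothesis of the next lemma.

\begin{lemma}\label{lem:linear}
Let $b_j,b_j'\to b$ and $\delta_j\to0^+$, with $(b_j'-b_j)/\delta_j\to\beta$ in $\R^{1+N}$. Suppose that $J_{b_j}$ and $J_{b_j'}$ converge to $J_b$ as maps $\R^{1+N}\to L^1$. Then $(u_{b_j'}-u_{b_j})/\delta_j\to J_b\beta$ in $L^2_{loc}(\R^n\setminus\overline{D_a})$.
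\end{lemma}

\begin{proof}
For poles in a compact set disjoint from $\overline{D_a}$, the Green functions of $\Omega_{b_j}$ and $\Omega_{b_j'}$ are harmonic and uniformly bounded on a fixed neighbourhood of $\overline{D_a}$. On that compact set, the two sides of \eqref{eq:sandwich} are therefore $J_{b_j}(b_j'-b_j)+O(\delta_j^2)$ and $J_{b_j'}(b_j'-b_j)+O(\delta_j^2)$. After division by $\delta_j$ both are bounded and converge in $L^1$ to $J_b\beta$.
\end{proof}

Next we prove a Runge property, by the usual duality argument \cite{Lax}. Fix once and for all $R=2(2+\sqrt{2n})$.

\begin{lemma}\label{lem:runge}
Let $x$ be a singular point of $u_b$ and let $r$ be small. Suppose $\varphi\in H^1(B_{Rr}(x))$ vanishes on $K_b$ and is harmonic off $K_b$. Then $\varphi$ is a limit in $L^2(B_r(x))$ of Jacobi fields $J_b\beta$ with $\beta\in\bigcup_N\R^{1+N}$.
\end{lemma}

\begin{proof}
Let $\rho\in L^2(B_r(x))$ annihilate all Jacobi fields, and put $F=G_b\rho\in H^1_0(\Omega_b)$. By symmetry of the Green function and density of the span of the $\psi_i$, $F$ vanishes on $\partial D_a$. Being harmonic in $\Omega_b\setminus\overline{B_r(x)}$, it vanishes on $D_a$, and hence on the component of that set containing $D_a$.

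On any other component $\Delta u_b=1$, and $u_b\le r^2$ on its boundary by \eqref{eq:sing}. So $u_b\le r^2$ throughout, and the lower bound $\rho^2/2n$ for suprema on balls of radius $\rho$ confines the component to $B_{Rr/2}(x)$. Thus $F$ is supported in $\overline{B_{Rr/2}(x)}$. Take $\zeta\in C_c^\infty(B_{Rr}(x))$ equal to one near this ball. Since $\zeta\varphi\in H^1_0(\Omega_b)$ and $F\in H_0^1(\Omega_b\cap B_{Rr}(x))$,
\[\int\rho\varphi=\int\nabla F\cdot\nabla(\zeta\varphi)=\int\nabla F\cdot\nabla\varphi=0.\]
The lemma follows from the Hahn--Banach theorem.
\end{proof}

\section{Singular points of rank at least two}

We begin with a three ball lemma of a kind familiar from the work of Simon \cite{Si}.

\begin{lemma}\label{lem:three}
There is an $\epsilon_0=\epsilon_0(n)>0$ with the following property. Let $\gamma\in\{\frac43,\frac32\}$, let $L$ be a subspace of codimension at least two, and let $w$ be admissible in $B_r$ and harmonic outside the cone $\{\dist(y,L)\le\epsilon_0|y|\}$. If $0<\|w\|_r\le2^\gamma\|w\|_{r/2}$, then $\|w\|_\rho\ge c\rho^\gamma$ for some $c>0$ and all $\rho\le r$.
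\end{lemma}

\begin{proof}
It is enough to show that the hypothesis passes from $r$ to $r/2$. If this fails for a sequence $\epsilon_0\to0$, then rescaling and taking a limit gives $w\in H^1_{loc}(B_1)$ with $\|w\|_{1/2}=1$, $\|w\|_1\le2^\gamma$ and $\|w\|_{1/4}\le2^{-\gamma}$. This $w$ is harmonic off a subspace of zero capacity, and so is harmonic. Hence $\|w\|_\rho^2=\sum_kc_k(2\rho)^{2k}$ with $c_k\ge0$ and $\sum c_k=1$. It follows that $\sum c_k(4^{k-\gamma}+4^{\gamma-k})\le2$, which is impossible as $\gamma$ is not an integer.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $x$ be a singular point of $u_b$ of rank at least two, and $L=\ker p$. There is an $r_0>0$ such that the following hold for the functions $\tilde u=u_{\tilde b}(\tilde x+\cdot)$, where $\tilde x$ is singular for $u_{\tilde b}$ and $(\tilde x,\tilde b)$ is sufficiently close to $(x,b)$.
\begin{enumerate}
\item The zeros of $\tilde u$ in $B_{r_0}$ lie in the cone of Lemma \ref{lem:three}.
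\item The difference $W$ of two such functions satisfies $\|W\|_r\le C(r/r_0)^{3/2}\|W\|_{r_0}$ for all $r\le r_0$, where $C=C(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\epsilon>0$, we can choose $r_0$ and then the neighbourhood of $(x,b)$ so that $\|\tilde u-p\|_{2r_0}\le\epsilon r_0^2$. By \eqref{eq:monneau} and admissibility, $|\tilde u-p|\le C\epsilon|y|^2$ in $B_{r_0}$, which gives (1). Since $W=O(|y|^2)$, Lemma \ref{lem:three} forces $\|W\|_{r/2}\le2^{-3/2}\|W\|_r$ for every $r\le r_0$, which gives (2).
\end{proof}

\begin{lemma}\label{lem:Vlow}
In the same situation there are $r_1\le r_0$, an integer $N$ and a subspace $V\subset\R^{1+N}$ of dimension $n+1$ such that
\begin{equation}\label{eq:Vlow}
\|J_b\beta\|_{x,r_1}<2^{4/3}\|J_b\beta\|_{x,r_1/2}\quad\text{for all }\beta\in V\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
As $r\to0$ the sets $K^r=r^{-1}(K_b-x)\cap\overline{B_R}$ lie in shrinking neighbourhoods of $L$. Hence there are Lipschitz functions $\chi_r$ that vanish near $K^r$ and tend to $1$ in $H^1(B_R)$. For an affine function $\ell$, let $\varphi_\ell$ minimise the Dirichlet integral in $\chi_r\ell+H^1_0(B_R\setminus K^r)$. Its energy is at most that of $\chi_r\ell$ and its boundary values tend to $\ell$, so $\varphi_\ell\to\ell$ in $H^1(B_R)$. Affine functions satisfy $\|\ell\|_1\le2\|\ell\|_{1/2}$. It remains to take $r_1=r$ small and apply Lemma \ref{lem:runge} as $\ell$ runs over a basis.
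\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isolated} for rank at least two]
Suppose singular points $(x_j,t_j)\ne(x,t)$ converge to $(x,t)$. Put $\delta_j=|x_j-x|+|t_j-t|$, and assume $(x_j-x,t_j-t)/\delta_j\to(\xi,\tau)$. By \eqref{eq:sandwich}, the admissible functions $\delta_j^{-1}\big(u_{t_j}(x_j+\cdot)-u_t(x+\cdot)\big)$ are bounded near $0$. A subsequence converges to $(\xi\cdot\nabla u_t+\tau w)(x+\cdot)$ with $w\ge g_t$. By Lemma \ref{lem:stable},
\[\|\xi\cdot\nabla u_t+\tau w\|_{x,r}=O(r^{3/2}).\]
Since $\|\nabla u_t\|_{x,r}=O(r)$, Lemma \ref{lem:green} gives $\tau=0$. Then $|\xi|=1$ and $x$ is degenerate.
\end{proof}

\section{Singular points of rank one}

\subsection{The cubic expansion}

A solution of the \emph{thin obstacle problem} is a continuous superharmonic function that is nonnegative on $H$ and harmonic away from its zeros in $H$. Its odd part is harmonic and its even part is again a solution. Solutions are $C^1$ up to $H$ from either side \cite{AC}. Homogeneous solutions of degree $2$ are harmonic polynomials \cite[\S1.3]{GP}, there are no nonzero ones of degree in $(2,3)$ \cite{FrS}, and those of degree $3$ vanish on $H$ \cite[Lemma 5.1]{FRS}. The last of these therefore have the form \eqref{eq:q}.

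The next lemma collects results of \cite{FS,FRS,FrS}. Uniqueness of $q$ is due to \cite{FRS}, and we include a short proof.

\begin{lemma}\label{lem:cubic}
Let $u$ be a bounded local solution in $B_{2\rho}$ with a singular point at $0$ and $p=\frac12y_n^2$. Then
\begin{equation}\label{eq:thin}
\{u=0\}\cap B_\rho\subset\{|y_n|\le C_0|y|^{3/2}\},
\end{equation}
where $C_0$ depends only on $n$, $\rho$ and $\sup u$. Moreover $\|u-p-q\|_r=o(r^3)$ for some $q$ of the form \eqref{eq:q} with $Q\ge0$.
\end{lemma}

\begin{proof}
Put $v=u-p$. By \cite[\S2]{FS} there is a $\lambda>2$ such that $r^{-\lambda}\|v\|_r$ is nondecreasing and every limit of $v(r\cdot)/\|v\|_r$ as $r\to0$ is a nonzero $\lambda$-homogeneous solution of the thin obstacle problem (unless $v\equiv0$). By the gap above, $\lambda\ge3$. So $|v|\le C|y|^3$ in $B_\rho$, which gives \eqref{eq:thin}, and every limit of $r^{-3}v(r\cdot)$ has the form \eqref{eq:q}. As $\Delta v=-\chi_{\{u=0\}}$, the set $\{u=0\}\cap B_r$ has volume $O(r^{n+1})$.

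Let $\tilde q$ be any function of the form \eqref{eq:q} with $Q\ge0$. Then $\Delta\tilde q$ is a nonpositive measure on $H$, where $v\ge0$, and $|\tilde q|\le C|y|^{7/2}$ on $\{u=0\}$. Hence
\[\frac{d}{dr}\Big(r^{-n-5}\int_{\partial B_r}v\tilde q\Big)=r^{-n-5}\int_{B_r}(\tilde q\Delta v-v\Delta\tilde q)\ge-Cr^{-1/2}.\]
The bounded quantity in brackets therefore converges as $r\to0$. So the difference of two limits of $r^{-3}v(r\cdot)$ is orthogonal to both of them, and vanishes.
\end{proof}

\subsection{Isolation}

\begin{proof}[Proof of Theorem \ref{thm:isolated} for rank one]
Take coordinates centred at the singular point of $u=u_t$, with $p=\frac12y_n^2$ and $Q>0$. Suppose singular points $(x_j,t_j)\ne(0,t)$ converge to $(0,t)$, and put $w_j=u_{t_j}-u$. We may assume that the $w_j$ are all nonnegative or all nonpositive. Note that $x_j\ne0$. Otherwise $w_j=O(|y|^2)$ with $t_j\ne t$, contradicting \eqref{eq:sandwich} and Lemma \ref{lem:green}.

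Fix a small $r_0$, and let $r_j$ be the supremum of $|x_j|$ and all $r\le r_0$ with $\|w_j\|_r\ge r^3$. Then $r_j\to0$, and the functions $v_j=r_j^{-3}(u_{t_j}-p)(r_j\cdot)$ are bounded in $L^2_{loc}(\R^n)$. They are admissible, superharmonic, nonnegative on $H$, and harmonic outside shrinking neighbourhoods of $H$. Along a subsequence they converge to a solution $v=q+w$ of the thin obstacle problem (the limit is harmonic where it is positive, because $v_+$ is subharmonic). Here $w$ is admissible and has one sign. We may also assume that $x_j/r_j\to z$. By the choice of $r_j$,
\begin{equation}\label{eq:alt}
|z|=1\quad\text{or}\quad\|w\|_1=1.
\end{equation}

Superharmonicity in half-balls gives $v_j\ge-C|y_n|$ in $B_2$. Evaluating this at $x_j/r_j$, where $u_{t_j}(r_j\cdot)$ vanishes, we get $|(x_j)_n|\le Cr_j^2$. So $z\in H$, and we may assume $(x_j)_n/r_j^2\to\sigma$. Passing to the limit in \eqref{eq:monneau} at $x_j$ gives $\|v+\sigma y_n\|_{z,\rho}=O(\rho^2)$. Denoting even parts by a subscript $e$, we conclude that
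\begin{equation}\label{eq:second}
\|v_e\|_{z,\rho}=O(\rho^2)\quad\text{as }\rho\to0.
\end{equation}

Suppose $w\le0$. Then $w=0$ on $H$, so $w_e=-\alpha|y_n|$ with $\alpha\ge0$. The normal derivative of $v_e$ at $z$ is $-Q(z)-\alpha$, and it vanishes by \eqref{eq:second}. Hence $z=0$ and $w=0$, contrary to \eqref{eq:alt}.

So $w\ge0$ and $w\not\equiv0$. By the Herglotz representation, $w_e$ is the sum of $\alpha|y_n|$, for some $\alpha\ge0$, and the Poisson integral of $w|_H$. In particular its mean over $B_\rho$ is $O(\rho)$ for large $\rho$, and subharmonicity gives $w_e=O(|y|)$.

We claim that $w|_H$ has compact support. Let $\zeta\in H$ with $\rho=|\zeta|$ large. Since $Q>0$, we have $v_e\le-c\rho^2|y_n|+C\rho$ on $B_{\epsilon\rho}(\zeta)$, for fixed constants with $0<n\epsilon\le c$. The harmonic polynomial $\rho(|y'-\zeta|^2-(n-1)y_n^2)$ is nonnegative on $H$ and exceeds $v_e$ on the boundary of this ball. The maximum principle gives $w(\zeta)=v_e(\zeta)=0$, as claimed. It follows that $\alpha>0$, since a nonzero nonnegative subharmonic function cannot tend to zero at infinity.

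Now consider
\[Z=3v_e-y\cdot\nabla v_e=3w_e-y\cdot\nabla w_e.\]
This function is continuous, vanishes at the zeros of $v_e$ in $H$, is harmonic elsewhere, and equals $2\alpha|y_n|+o(1)$ at infinity. The maximum principle gives first $Z\ge0$ and then $Z\ge2\alpha|y_n|$. On the other hand, by \eqref{eq:second} and Almgren's frequency formula \cite{GP}, $s^{-2}v_e(z+s\,\cdot)$ converges along a sequence $s\to0$ to an even homogeneous solution $h$ of degree two, possibly zero. Thus $h$ is an even quadratic form, and as $z\in H$,
\[s^{-1}Z(z+se_n)\to-z\cdot\nabla h(e_n)=0.\]
This contradicts $\alpha>0$.
\end{proof}

\section{Harmonic functions off a thin set}

For a function $w$ write $w^*(s,\theta)=e^{-2s}w(e^s\theta)$ on the cylinder $\R\times S^{n-1}$. The Laplacian of $w$ becomes $\mathcal Lw^*$, where
\[\mathcal L=\partial_s^2+(n+2)\partial_s+\Delta_\theta+2n.\]
The Fourier transform in $s$, which we take to be unitary, turns $\mathcal L$ into $\Delta_\theta+\nu$, with
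\[\nu=z(z+n-2)=2n-\tau^2+i(n+2)\tau,\qquad z=2+i\tau.\]
For $Y\in H^1(S^{n-1})$ put $B_\tau(Y)=\int|\nabla Y|^2+(\tau^2-2n)|Y|^2$. In this section, norms without subscripts are $L^2$ norms.

\subsection{Positivity on the sphere}

The form $B_\tau$ is indefinite for small $\tau$. It is nevertheless positive on solutions in the two hemispheres, whatever their values on the equator.

\begin{lemma}\label{lem:gamma}
There is a $c=c(n)>0$ such that, if $\tau\ne0$ and $Y\in H^1(S^{n-1})$ satisfies $(\Delta_\theta+\nu)Y=0$ off the equator $\{\theta_n=0\}$, then $B_\tau(Y)\ge c\tau^2\|Y\|^2$.
\end{lemma}

\begin{proof}
The claim is clear if $\tau^2\ge4n$, so by conjugation we may assume $0<\tau\le2\sqrt n$. Decomposing in spherical harmonics in $\theta'$, we may also assume that $Y$ is the product of a function of $\theta_n$ and a homogeneous harmonic polynomial $h(\theta')$ of degree $l$. If $l\ge3$ then $\int|\nabla Y|^2\ge3(n+1)\|Y\|^2$ and we are done. So let $l\le2$.

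Since $\nu$ is not real, $Y$ is determined by its values on the equator, and so is even. On the upper hemisphere it is a multiple of
\[h(\theta')\,{}_2F_1\big(\alpha,\alpha';\alpha+\alpha'+\tfrac12;1-\theta_n^2\big),\qquad\alpha=\frac{l-z}2,\quad\alpha'=\frac{l+z+n-2}2.\]
Gauss's connection formula at $1$ shows that $-\partial_{\theta_n}Y=mY$ on the equator, where
\[m=2\,\Theta(\alpha)\Theta(\alpha'),\qquad\Theta(x)=\Gamma(x+\tfrac12)/\Gamma(x).\]
By Green's formula, $B_\tau(Y)-i(n+2)\tau\|Y\|^2$ is a nonnegative multiple of $m$. It remains to find the argument of $m$.

For $x\ge0$, the series for $\Gamma'/\Gamma$ shows that $\Theta(x+i\tau/2)$ has argument
\[\vartheta(x)=\int_x^{x+1/2}\sum_{k\ge0}\frac{\tau/2}{(\sigma+k)^2+\tau^2/4}\,d\sigma.\]
This is positive and strictly decreasing in $x$, and $\vartheta(0)+\vartheta(\frac12)=\pi/2$. The reflection formula gives $\Theta(\alpha)=\tan(\pi\alpha)\,\Theta(\frac12-\alpha)$. Because $2\operatorname{Re}\alpha$ is an integer and $\operatorname{Im}\alpha<0$, the factor $\tan(\pi\alpha)$ has argument $-\pi/2$. Therefore
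\[\arg m=-\frac\pi2+\omega,\qquad\omega=\vartheta\Big(\frac{3-l}2\Big)+\vartheta\Big(\frac{l+n}2\Big).\]
In our range of $\tau$ we have $c\tau\le\omega\le2\vartheta(\frac12)<\pi/2$. Hence
\[B_\tau(Y)=(n+2)\tau\tan\omega\,\|Y\|^2\ge c\tau^2\|Y\|^2.\qedhere\]
\end{proof}

\subsection{The lower bound}

Let $S_\eta=\{|y_n|\le\eta|y|^{3/2}\}$, and recall the constant $R=R(n)$ of Lemma \ref{lem:runge}.

\begin{proposition}\label{prop:lower}
There are $\eta,C_*>0$ depending only on $n$ with the following property. Let $\varphi$ be admissible on $\R^n$ and harmonic off $S_\eta\cap\overline{B_R}$, and suppose that $\varphi=y_n\,k\cdot y'+O(|y|)$ at infinity for some $k\in\R^{n-1}$. Let $0<r<1/100$, and let $W$ be admissible in $B_1$ and harmonic off $S_\eta\cup\overline{B_r}$. Then
\[\|\varphi\|_1\le C_*\big(\|W-\varphi\|_1+r^{-2}\|W\|_{8r}\big).\]
\end{proposition}

So a function that is close to $\varphi$ at unit scale cannot decay faster than quadratically.

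\begin{proof}
Let $\epsilon$ be the quantity in brackets. Choose smooth cutoffs $\zeta_i(s)\in[0,1]$, with derivatives bounded independently of $r$, as follows.
\begin{itemize}
\item $\zeta_1$ is supported in $2r\le e^s\le\frac12$ and equals one for $3r\le e^s\le\frac14$.
\item $\zeta_2$ vanishes for $e^s\le\frac14$ and equals $1-\zeta_1$ elsewhere.
\item $\zeta_3$ vanishes for $e^s\le2R$ and equals one for $e^s\ge3R$.
\end{itemize}
With $Y_k=\theta_n\,k\cdot\theta'$, put
\[U=\zeta_1W^*+\zeta_2\varphi^*-\zeta_3Y_k.\]
This lies in $H^1$ of the cylinder, and $\mathcal LU$ has compact support. Set
\[X=\|\partial_sU\|,\qquad M=X+\epsilon+|k|,\qquad E=\eta^{1/2}M+\epsilon.\]
We shall prove that $\|\varphi\|_1\le CX$, that $|k|\le CE$, and that $X^2\le CEM$. The last two give $M\le CE$. For small $\eta$ this yields $M\le C\epsilon$, and the proposition follows.

\smallskip
\emph{Step 1: local bounds.} For $e^s\ge3R$, $U$ comes from a harmonic function of growth $O(|y|)$. Expanding it in spherical harmonics gives $\|U(\log3R,\cdot)\|\le CX$, and so
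\begin{equation}\label{eq:growth}
\|U(s,\cdot)\|\le CX(1+|s|)^{1/2}\quad\text{for all }s.
\end{equation}
Since $U=\varphi^*$ for $1\le e^s\le2$ and $\varphi^2$ is subharmonic, $\|\varphi\|_1\le CX$. Let $I_\sigma$ be the slab $\{|s-\sigma|\le1\}$. By \eqref{eq:growth}, the definition of $\epsilon$ and \eqref{eq:adm}, the $H^1$ norms of $W^*$ on $I_\sigma\cap\operatorname{supp}\zeta_1$ and of $\varphi^*$ on $I_\sigma\cap\operatorname{supp}\zeta_2$ are at most $CM(1+|\sigma|)^{1/2}$. The $H^1$ norm of $W^*$ on $\{2r\le e^s\le3r\}$ is at most $C\epsilon$.

\smallskip
\emph{Step 2: $U$ almost solves the equation off the equator.} Let $\psi$ vanish on $\{\theta_n=0\}$ and be locally $H^2$ on each closed half of the cylinder. Write $[\psi]_\sigma$ for the sum of its two $H^2$ norms on $I_\sigma$. Suppose that
\begin{equation}\label{eq:tame}
[\psi]_\sigma\le\Lambda(1+|\sigma|)^{1/2}\ \text{ for all }\sigma,\qquad[\psi]_{\log2r}\le\Lambda.
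\end{equation}
We claim that
\begin{equation}\label{eq:test}
|\langle\mathcal LU,\psi\rangle|\le C\Lambda E.
\end{equation}
To see this, expand
\[\mathcal LU=\big(\zeta_1\mathcal LW^*+\zeta_2\mathcal L\varphi^*\big)+\big([\mathcal L,\zeta_1]W^*+[\mathcal L,\zeta_2]\varphi^*\big)-\mathcal L(\zeta_3Y_k).\]
The first term vanishes for $e^s>R$. On $I_\sigma$ it has $H^{-1}$ norm at most $CM(1+|\sigma|)^{1/2}$, and is supported in $\{|\theta_n|<d\}$ with $d=2\eta e^{\sigma/2}$. When pairing with it we may therefore multiply $\psi$ by a cutoff $\chi(\theta_n/d)$. The Poincar\'e and trace inequalities give
\[\|\chi\psi\|_{H^1(I_\sigma)}\le C\|\nabla\psi\|_{L^2(I_\sigma\cap\{|\theta_n|\le2d\})}\le Cd^{1/2}[\psi]_\sigma.\]
Summing over a partition of unity in $s$, the first term contributes at most $C\Lambda\eta^{1/2}M$.

The second term is supported in $\{2r\le e^s\le3r\}$ and in $\{\frac14\le e^s\le\frac12\}$. On the latter set it equals $[\mathcal L,\zeta_1](W^*-\varphi^*)$. So its $H^{-1}$ norm is at most $C\epsilon$, and it contributes at most $C\Lambda\epsilon$. The third term contributes at most $C\Lambda|k|$.

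Finally take $\psi=Y_k$. Integration by parts gives $\langle\mathcal LU,Y_k\rangle=0$, whereas $\langle\mathcal L(\zeta_3Y_k),Y_k\rangle=(n+2)\|Y_k\|_{L^2(S^{n-1})}^2$. The bounds on the first two terms thus give $|k|\le CE$, and \eqref{eq:test} follows.

\smallskip
\emph{Step 3: the energy is small.} Put $\mathcal E(U)=|\partial_sU|^2+|\nabla_\theta U|^2-2nU^2$. If $w$ is admissible and $\zeta(s)\ge0$ has compact support, then testing \eqref{eq:adm} against $\zeta(\log|y|)|y|^{-n-2}$ gives
\[\iint\zeta\,\mathcal E(w^*)\le\frac12\iint\big(\zeta''-(n+2)\zeta'\big)(w^*)^2.\]
We use this for $W^*$ with $\zeta_1$. It also holds for $\tilde\varphi=\varphi^*-\zeta_3Y_k$ with $\zeta_2$, up to an error $C|k|M$, since $\tilde\varphi$ decays exponentially and $\mathcal L\tilde\varphi=-\mathcal L(\zeta_3Y_k)$ for $e^s>R$. On $\{\frac14\le e^s\le\frac12\}$ we have $\zeta_1+\zeta_2=1$, so the two right hand sides cancel there up to $C\epsilon M$. On the same set, convexity gives
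\[\mathcal E(U)\le\zeta_1\mathcal E(W^*)+\zeta_2\mathcal E(\tilde\varphi)+C|W^*-\tilde\varphi|\big(|W^*|+|\tilde\varphi|+|\nabla W^*|+|\nabla\tilde\varphi|\big).\]
All contributions from $\{2r\le e^s\le3r\}$ are $O(\epsilon^2)$. Adding up,
\begin{equation}\label{eq:energy}
\int B_\tau(\hat U)\,d\tau=\iint\mathcal E(U)\le CEM.
\end{equation}

\smallskip
\emph{Step 4: the energy controls $X$.} For $\tau\ne0$ write $\hat U(\tau)=Y+Z$, where $Y$ is as in Lemma \ref{lem:gamma} and $Z$ vanishes on the equator. Since $\int\nabla Y\cdot\nabla\bar Z=\nu\int Y\bar Z$,
\[B_\tau(\hat U)=B_\tau(Y)+B_\tau(Z)+2(n+2)\operatorname{Re}\langle i\tau\hat U,Z\rangle.\]
The Dirichlet eigenvalues of the two hemispheres are $\nu_j=j(j+n-2)$, $j\ge1$. Let $\Pi_j$ be the corresponding projections. As $\nu_2=2n$, we have $B_\tau(Z)\ge\tau^2\|Z\|^2-(n+1)\|\Pi_1Z\|^2$. With Lemma \ref{lem:gamma} this gives
\begin{equation}\label{eq:freq}
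c\tau^2\|\hat U\|^2\le B_\tau(\hat U)+(n+1)\|\Pi_1Z\|^2-2(n+2)\operatorname{Re}\langle i\tau\hat U,Z\rangle.
\end{equation}
To bound the last two terms, note that $(\Delta_\theta+\nu)Z=\widehat{\mathcal LU}$ on the open hemispheres, and that
\begin{equation}\label{eq:resolvent}
|\nu-\nu_j|=|z-j|\,|z+j+n-2|\ge c(j^2+\tau^2)\quad\text{for }j\ne2.
\end{equation}

The range of $\Pi_1$ is spanned by $(\theta_n)_\pm$. Applying \eqref{eq:test} to $\psi=\chi(s)(\theta_n)_\pm$ with $\chi\in H^2(\R)$, we see that the corresponding components of $\mathcal LU$ have norm at most $CE$ in $H^{-2}(\R)$. So $\int\|\Pi_1Z\|^2d\tau\le CE^2$ by \eqref{eq:resolvent}.

For the last term, define $\psi$ by solving $(\Delta_\theta+\bar\nu)\hat\psi=i\tau\hat U$ on the hemispheres with zero boundary values. By \eqref{eq:resolvent} and elliptic regularity, $(1-\Pi_2)\psi$ has $H^2$ norm at most $CX$ on each half of the cylinder. In the remaining component a factor $\tau$ cancels, leaving $\Pi_2\hat\psi=-\Pi_2\hat U/(n+2-i\tau)$. Thus $\partial_s\Pi_2\psi$ has $H^1$ norm at most $CX$, and
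\[(n+2)\Pi_2\psi=\partial_s\Pi_2\psi-\Pi_2U.\]
By \eqref{eq:growth}, and because $U=0$ for $e^s\le2r$, condition \eqref{eq:tame} holds with $\Lambda=CX$. Hence, by Plancherel's theorem and \eqref{eq:test},
\[\Big|\int\langle i\tau\hat U,Z\rangle\,d\tau\Big|=|\langle\mathcal LU,\psi\rangle|\le CXE.\]
Integrating \eqref{eq:freq} and using \eqref{eq:energy} now gives $X^2\le CEM$.
\end{proof}

\section{The moduli space of degenerate singularities}\label{sec:moduli}

This section completes the proof of Theorem \ref{thm:main}. By Lemma \ref{lem:compact} and Theorem \ref{thm:isolated}, a flow with no degenerate singular point has finitely many singular points. So we must show that degenerate points occur only for a null set of $a$.

\subsection{A Sard lemma}

A \emph{secant vector} at a point $z$ of a set $\mathcal Z$ in Euclidean space is a limit of $(z_j'-z_j)/\delta_j$, where $z_j,z_j'\in\mathcal Z$ tend to $z$ and $\delta_j\to0^+$.

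\begin{lemma}\label{lem:sard}
Let $\mathcal Z\subset\R^d\times\R^{1+N}$ be compact, and let $V\subset\R^{1+N}$ be a subspace of dimension $d+1$. Suppose that for each $z\in\mathcal Z$ there is a nonzero $v\in\R^d$ such that every secant vector at $z$ of the form $(\lambda v,\beta)$, with $\lambda\in\R$ and $\beta\in V$, has $\beta=0$. Then the projection of $\mathcal Z$ to the last $N$ coordinates has measure zero.
\end{lemma}

\begin{proof}
Put $F=\{0\}\times V$. No nonzero secant vector lies in $F$, so the orthogonal projection $\mathcal Z\to F^\perp\cong\R^N$ is locally bi-Lipschitz. Hence $\mathcal Z$ is a finite union of graphs of Lipschitz maps from compact subsets of $F^\perp$ to $F$.

Almost every point of such a subset is a density point at which a Lipschitz extension of the map is differentiable. The tangent plane $T$ there is complementary to $F$ and consists of secant vectors. So $T$ contains a vector $(v,\beta)$ with $\beta\in V$, and by hypothesis $\beta=0$. The projection of $T$ to the last $N$ coordinates therefore has a kernel, and the area formula gives the result.
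\end{proof}

\subsection{Reduction to a compact family}

Consider the tuples $(a,t,x,\xi)$ in which $x$ is a singular point of $u_{t,a}$ of rank at least two and $\xi$ is a unit vector with $\|\xi\cdot\nabla u_{t,a}\|_{x,r}=O(r^{3/2})$. Consider also the tuples $(a,t,x,e,\xi)$ in which $x$ has rank one, $p=\frac12(e\cdot y)^2$, and $\xi\perp e$ is a unit vector with $Q(\xi)=0$. Both form Borel sets, since $u_b$ is continuous in $b$. By the Jankov--von Neumann theorem \cite[\S18.A]{Ke}, their projections to the variable $a$ are measurable and admit measurable sections.

Suppose one of the projections has positive measure, and fix a section over it. By the theorems of Lusin and Egorov, there is a compact set $A$ of positive measure on which the section is continuous, as is each map $a\mapsto J_{(t(a),a)}\beta\in L^1$. In the case of rank one we also arrange that $q$ is continuous on $A$, and that the error $o(r^3)$ in Lemma \ref{lem:cubic} is uniform on $A$.

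Choose $a^0\in A$ all of whose neighbourhoods meet $A$ in positive measure. We shall use the singular point at $a^0$ to choose $N$ and $V$, and replace $A$ by a small closed neighbourhood of $a^0$ in $A$. By Fubini's theorem we can then fix $(a_i)_{i>N}$ so that the resulting slice of $A$ has positive measure in $\R^N$. Let $\mathcal Z$ be the compact set of points $(x,b)$, or $(x,e,b)$ for rank one, given by the section over this slice. We now regard $b$ as a point of $\R^{1+N}$. Verifying the hypothesis of Lemma \ref{lem:sard} for $\mathcal Z$ will give a contradiction. Note that Lemma \ref{lem:linear} applies to sequences in $\mathcal Z$.

\subsection{Rank at least two}

Here $d=n$ and $v=\xi$. Take $r_0$, $r_1$, $N$ and $V$ from Lemmas \ref{lem:stable} and \ref{lem:Vlow} at $a^0$. Shrink $A$ so that the conclusions of both lemmas hold throughout $A$. Lemma \ref{lem:three} then shows that at each point of $\mathcal Z$, and for each nonzero $\beta\in V$,
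\begin{equation}\label{eq:slow}
\|J_b\beta\|_{x,r}\ge cr^{4/3}\quad\text{for }r\le r_1.
\end{equation}
Let $(\lambda\xi,\beta)$, with $\beta\in V$, be a secant vector at $(x,b)$. By Lemma \ref{lem:linear},
\[\delta_j^{-1}\big(u_{b_j'}(x_j'+\cdot)-u_{b_j}(x_j+\cdot)\big)\to(\lambda\xi\cdot\nabla u_b+J_b\beta)(x+\cdot)\quad\text{in }L^2(B_{r_0}).\]
By Lemma \ref{lem:stable} the limit is $O(r^{3/2})$ in mean square on $B_r$. The same is true of its first term, by the choice of $\xi$. So $\|J_b\beta\|_{x,r}=O(r^{3/2})$, and $\beta=0$ by \eqref{eq:slow}.

\subsection{Rank one}

Here $d=2n-1$, and we use a chart of $\R^n\times S^{n-1}$. Choose rotations $O(e)$, depending smoothly on $e$, with $O(e)e_n=e$, and put $T(x,e)y=x+O(e)y$. After shrinking $A$, the functions $u_b\circ T(x,e)$ satisfy \eqref{eq:thin} with the same $\rho$ and $C_0$. Put $C_1=6C_0+1$. Fix $r_0<\rho/4R$ so small that $C_1r_0^{1/2}\le\eta$ and Lemma \ref{lem:runge} applies at $a^0$ with $r=r_0$.

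\smallskip
\emph{The choice of $V$.} Let $K\subset S_\eta$ be the set of zeros in $\overline{B_R}$ of $y\mapsto u_b(T(x,e)(r_0y))$, taken at $a^0$. The harmonic polynomials
\[1,\quad y_1,\ldots,y_n,\quad y_ny_1,\ldots,y_ny_{n-1}\]
span a space of dimension $2n$. We correct them so that they vanish on $K$. If $K$ has zero capacity there is nothing to do. Otherwise, for $n\ge3$, we subtract from each the decaying solution of the Dirichlet problem in $\R^n\setminus K$ with the same values on $K$. For $n=2$ we subtract the bounded solution, and replace the constant by the Green function with pole at infinity.

This produces a space of dimension $2n$ of functions $\varphi$ that satisfy the hypotheses of Proposition \ref{prop:lower}. By unique continuation, no nonzero member vanishes on $B_1$. Applying Lemma \ref{lem:runge} to a basis, we find $N$, a subspace $V\subset\R^{1+N}$ of dimension $2n$, and an isomorphism $\beta\mapsto\varphi_\beta$ from $V$ to this space, such that
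\begin{equation}\label{eq:Vtop}
\big\|(J_b\beta)(T(x,e)(r_0\,\cdot))-\varphi_\beta\big\|_1<\frac1{2C_*}\|\varphi_\beta\|_1\quad\text{for }\beta\in V\setminus\{0\}.
\end{equation}
Shrink $A$ so that \eqref{eq:Vtop} holds throughout $A$, with the same functions $\varphi_\beta$.

\smallskip
\emph{The choice of $v$.} Fix $(x,e,b)\in\mathcal Z$ and write $T=T(x,e)$. Let $\Phi=\frac12y_n^2+q$ be the expansion of $u_b\circ T$, and express $\xi\in H$ in the same coordinates. We slide the marked point along the surface $y_n=-P(y')$ in the direction $\xi$, setting
\[x(s)=T\big(s\xi-s^2P(\xi)e_n\big),\qquad e(s)=O(e)\frac{e_n+s\nabla P(\xi)}{|e_n+s\nabla P(\xi)|}.\]
Let $v\ne0$ be the derivative of this path at $s=0$, and let $\gamma_s=T^{-1}\circ T(x(s),e(s))$. If $|s|\le\delta$ and $|y|\le8\delta$, then $\gamma_sy=y+s\xi+O(\delta^2)$ and
\[(\gamma_sy)_n=y_n-s\nabla P(\xi)\cdot y'-s^2P(\xi)+O(\delta^3).\]
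Since $Q\ge0$ and $Q(\xi)=0$, the form $Q$ is invariant under translation along $\xi$. So
\[q(y+s\xi)=q(y)+y_n\big(s\nabla P(\xi)\cdot y'+s^2P(\xi)\big).\]
The two cubic corrections cancel, and we obtain
\begin{equation}\label{eq:slide}
\Phi(\gamma_sy)=\Phi(y)+O(\delta^4).
\end{equation}

\smallskip
\emph{Secant vectors.} Suppose $(\lambda v,\beta)$ is a secant vector at $(x,e,b)$ with $\beta\in V\setminus\{0\}$. Multiplying the $\delta_j$ by a constant, we may assume $|\lambda|\le1$. Let $T_j$ and $T_j'$ be the rigid motions attached to the two sequences in $\mathcal Z$, and put $s_j=-\lambda\delta_j$. The function
\[W_j=u_{b_j'}\circ T_j'\circ\gamma_{s_j}-u_{b_j}\circ T_j\]
is a difference of local solutions, so is admissible in $B_{r_0}$. It has three further properties.
\begin{enumerate}
\item $W_j/\delta_j\to(J_b\beta)\circ T$ in $L^2(B_{r_0})$. Indeed $T_j'\circ\gamma_{s_j}=T_j+o(\delta_j)$ by the definition of $v$, and the solutions are uniformly Lipschitz, so this follows from Lemma \ref{lem:linear}.
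\item $\|W_j\|_{8\delta_j}=o(\delta_j^3)$. By our choice of $A$, both $u_{b_j}\circ T_j$ and $u_{b_j'}\circ T_j'$ equal $\Phi+o(\delta_j^3)$ in mean square on $B_{10\delta_j}$, so this follows from \eqref{eq:slide}.
\item For large $j$, $W_j$ is harmonic off $\{|y_n|\le C_1|y|^{3/2}\}\cup\overline{B_{\delta_j}}$. For if $|y|\ge\delta_j$ then $|\gamma_{s_j}y|\le3|y|$ and $|(\gamma_{s_j}y)_n-y_n|\le C\delta_j|y|\le|y|^{3/2}$. So by \eqref{eq:thin} both solutions are positive off this set.
\end{enumerate}
By (3), Proposition \ref{prop:lower} applies to $W=\delta_j^{-1}W_j(r_0\,\cdot)$ and $\varphi_\beta$, with $r=\delta_j/r_0$. By (2), $r^{-2}\|W\|_{8r}\to0$. Using (1) and \eqref{eq:Vtop}, we get in the limit $\|\varphi_\beta\|_1\le\frac12\|\varphi_\beta\|_1$, which is absurd.

Thus the hypothesis of Lemma \ref{lem:sard} holds in both cases, and Theorem \ref{thm:main} is proved. \qed

\section{Varying the boundary data}

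We finish with the proof of Theorem \ref{thm:dirichlet}. The boundary data stay positive for $t\ge-\epsilon$ if $\epsilon>0$ is small. So the sets $K_b$ lie in a fixed compact subset of $D$, and they are empty for large $t$. This replaces Lemma \ref{lem:compact}.

Let $J_b\beta\in H^1(D)$ be the function that vanishes on $K_b$, is harmonic in $\Omega_b=D\setminus K_b$, and equals $\beta_0+\sum\beta_i\psi_i$ on $\partial D$. The proof of \eqref{eq:sandwich} now gives
\[J_b(b'-b)\le u_{b'}-u_b\le J_{b'}(b'-b),\]
and Lemma \ref{lem:linear} follows. The role of $g_t$ is played by the Jacobi field with boundary value one. It is lower semicontinuous in $b$. It is also positive on $\Omega_b$, because by the maximum principle every component of $\Omega_b$ reaches $\partial D$.

In the proof of Lemma \ref{lem:runge}, the function $F$ now vanishes on $\partial D$ together with its normal derivative. It therefore vanishes on every component of $\Omega_b\setminus\overline{B_r(x)}$ that reaches $\partial D$, and the other components lie in $B_{Rr/2}(x)$ as before. These are the only global properties used in Sections 4 to \ref{sec:moduli}, so the rest of the proof is unchanged. \qed

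\end{document}
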